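\documentclass{amsart}
\usepackage{amssymb, enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\e}{\epsilon}
\newcommand{\cl}{\overline}
\newcommand{\En}{\mathcal{E}}
\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SLE}{SLE}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title{Loewner curves with variable diffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Loewner chains driven by an It\^o process whose diffusivity $\kappa_t$ is random and varies in time. We prove that confining $\kappa_t$ to an interval $[a,b]$ guarantees that the chain is generated by a curve if and only if $a>4$ or $b<8$. Earlier results for variable diffusivity required the interval to avoid the value $8$. It follows that every It\^o process with c\`adl\`ag coefficients generates a curve. The special case $\kappa_t\equiv 8$ gives a proof of the existence of the $\SLE_8$ curve from the Loewner equation alone. The main tool is a deterministic criterion, in which the hyperbolic growth condition for H\"older domains is imposed only on the dead ends of the domain.
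\end{abstract}

\maketitle

\section{Introduction} \label{intro}

Let $\Hy$ be the upper half-plane, and let $\lambda$ be a continuous real function with $\lambda_0=0$. For $z\in\Hy$, the Loewner equation
\begin{equation} \label{LE}
\partial_t g_t(z)=\frac{2}{g_t(z)-\lambda_t}, \qquad g_0(z)=z,
\end{equation}
can be solved up to a maximal time $T_z$. The map $g_t$ sends $\Omega_t=\{z : T_z>t\}$ conformally onto $\Hy$, and the hulls $K_t=\Hy\setminus\Omega_t$ form the Loewner chain driven by $\lambda$. The chain is \emph{generated by a curve} if there is a continuous path $\gamma$ in $\cl\Hy$ such that, for every $t$, the unbounded component of $\Hy\setminus\gamma[0,t]$ is $\Omega_t$.

When $\lambda$ is a Brownian motion of speed $\kappa$, such a path exists and is the $\SLE_\kappa$ curve. It is natural to ask whether this persists for driving terms that resemble Brownian motion only infinitesimally. These are the It\^o processes
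\begin{equation} \label{Ito}
\lambda_t=\int_0^t\sqrt{\kappa_s}\,dB_s+\int_0^t v_s\,ds .
\end{equation}
Throughout, $B$ is a standard Brownian motion in a filtration satisfying the usual conditions. The \emph{diffusivity} $\kappa\geq0$ and the drift $v$ are progressively measurable, and $\int_0^t v_s^2\,ds<\infty$ almost surely for every $t$. In particular, $\kappa_t$ may react to the shape of $K_t$. Our purpose is to determine exactly which bounds $a\leq\kappa_t\leq b$ guarantee a curve.

\subsection{Background}

Write $f_t=g_t^{-1}$, and let
$$\Gamma_t(y)=f_t(\lambda_t+iy), \qquad y>0,$$
be the hyperbolic geodesic of $\Omega_t$ from the point of growth to infinity. We call it the \emph{axis}. The usual way to produce a curve is the following.

\begin{theorem}[Rohde--Schramm {\cite[Theorem 4.1]{RS05}}] \label{RS}
Suppose that $\gamma(t)=\lim_{y\downarrow0}\Gamma_t(y)$ exists for all $t$ and is continuous in $t$. Then the chain is generated by $\gamma$, and each $f_t$ extends continuously to $\cl\Hy$.
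\end{theorem}

The hypothesis holds if the convergence is locally uniform in $t$. Rohde and Schramm verified it for $\SLE_\kappa$, $\kappa\neq8$, by moment estimates for $f_t'$. These estimates degenerate at $\kappa=8$. That case was settled by G.~Lawler, O.~Schramm, and W.~Werner \cite{LSW04} through the scaling limit of the uniform spanning tree, and again by V.~Ambrosio and J.~Miller \cite{AM22} through the coupling with the Gaussian free field. Both proofs use structure that is lost when the driving term is perturbed, and we know of no earlier proof based on \eqref{LE} alone.

Non-constant diffusivity was considered by P.~Friz and A.~Shekhar \cite{FS17}, for values below $2$. The strongest result we are aware of keeps the diffusivity on one side of $8$.

\begin{theorem}[Yuan \cite{Yua21}, Margarint--Shekhar--Yuan \cite{MSY24}] \label{known}
Let $\lambda$ be as in \eqref{Ito}, with $a\leq\kappa_t\leq b$ for constants $0\leq a\leq b<\infty$. If $b<8$ or $a>8$, then almost surely the chain is generated by a curve.
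\end{theorem}

Our main theorem shows that the value $8$ is, by itself, no obstruction. The curve can be lost only if the diffusivity is allowed to range over all of $[4,8]$.

\begin{theorem} \label{main}
Let $0\leq a\leq b<\infty$.
\begin{enumerate}
\item[\textup{(i)}] Suppose that $a>4$ or $b<8$, and let $\lambda$ be as in \eqref{Ito} with $a\leq\kappa_t\leq b$. Then almost surely $\Gamma_t(y)$ converges as $y\downarrow 0$, locally uniformly in $t$, and the chain is generated by a curve.
\item[\textup{(ii)}] For all other $a$ and $b$ this is false. There is a martingale $\lambda_t=\int_0^t\sqrt{\kappa_s}\,dB_s$ with $\kappa_t\in\{4,8\}$ whose chain, with probability at least $1/2$, is not generated by a curve.
\end{enumerate}
\end{theorem}

Because the two ranges in (i) overlap, no bounds are needed when the diffusivity has a little regularity.

\begin{corollary} \label{cadlag}
Let $\lambda$ be as in \eqref{Ito}, and suppose that $\kappa$ is right-continuous with left limits. Then almost surely the chain is generated by a curve.
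\end{corollary}

This covers, for instance, every non-exploding solution of a stochastic differential equation with continuous coefficients. Our estimates are also stable near $\kappa=8$. P.~Friz, H.~Tran, and Y.~Yuan \cite{FTY21} proved that the $\SLE_\kappa$ curve is continuous in probability at every $\kappa\neq8$. For the uniform norm, we supply the remaining value.

\begin{corollary} \label{stable}
Let $\gamma^\kappa$ be the curve driven by $\sqrt\kappa B$. If $\kappa_n\to8$, then $\sup_{t\leq1}|\gamma^{\kappa_n}(t)-\gamma^8(t)|\to0$ in probability.
\end{corollary}

Our starting point is an idea of K.~Kinneberg \cite{Kin15}. In a H\"older domain, hyperbolic distance grows at most logarithmically in the reciprocal of the distance to the boundary \cite{BP82}. Kinneberg applies this to a geodesic that enters the dead end between a hull and the real line. He bounds the number of Whitney squares along the dead end, and from this the size of the transition hulls \cite[Lemma 3.3]{Kin15}. In his work the curve is given and the conclusion concerns $\lambda$. We use the same control of dead ends to construct the curve.

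We cannot ask for the H\"older property in all of $\Omega_t$, uniformly in $t$. This would make the $\SLE_8$ curve H\"older continuous, which it is not \cite{KMS21}. We therefore impose it only away from the axis. For $z\in\Omega_t$ put
$$Z_t(z)=X_t(z)+iY_t(z)=g_t(z)-\lambda_t, \qquad \delta_t(z)=\dist(z,\partial\Omega_t),$$
and let $\rho_t$ be the hyperbolic metric of $\Omega_t$.

\begin{definition}
The \emph{branch} of a point $w\in\Omega_t$ is the geodesic segment
$$\beta_t(w)=\{f_t(\Re g_t(w)+iy) : Y_t(w)\leq y\leq|Z_t(w)|\}.$$
\end{definition}

Thus the branch follows the geodesic from $w$ toward infinity until it is within bounded hyperbolic distance of the axis.

\begin{theorem} \label{det}
Let $\lambda$ be continuous on $[0,1]$, and assume the following.
\begin{enumerate}
\item[\textup{(H)}] There is $C_0\geq1$ such that
$$\rho_t(z,z')\leq C_0\left(1+\log^+\frac1{\min\{\delta_t(z),\delta_t(z')\}}\right)$$
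whenever $t\leq1$ and $z,z'$ lie on a branch $\beta_t(w)$ with $|Z_t(w)|\leq1$.
\item[\textup{(R)}] For each $z$ in a dense subset of $\Hy$, either $z\in\Omega_1$, or $\delta_t(z)\to0$ as $t\uparrow T_z$, or
\begin{equation} \label{rot}
\lim_{t\uparrow T_z}\frac{Y_t(z)}{|Z_t(z)|}=0 \quad\text{and}\quad \int_0^{T_z}\frac{Y_t(z)}{|Z_t(z)|^3}\,dt<\infty .
\end{equation}
\end{enumerate}
Then $\Gamma_t(y)$ converges as $y\downarrow0$, uniformly in $t\in[0,1]$.
\end{theorem}

Condition (H) excludes long, thin dead ends. Condition (R) prevents the chain from winding forever around a point that it does not approach, as it does in the spiral of D.~Marshall and S.~Rohde \cite{MR05}. Our counterexample is a random version of that spiral.

We borrow two further ideas. The distinction between dead ends and passages that the curve is forced to cross is central to the work of A.~Kemppainen and S.~Smirnov \cite{KS17}. Estimating the forward flow on a grid of starting points, in order to obtain bounds for all times at once, is the method of Yuan \cite{Yua21}.

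Section \ref{prelim} collects standard estimates. We prove Theorem \ref{det} in Section \ref{secdet}, and then Theorem \ref{main}(i) and its corollaries in Section \ref{secito}. The counterexample is constructed in Section \ref{secspiral}.

\section{Preliminaries} \label{prelim}

We write $B(z,r)$ for the open Euclidean disk and $\log^+x=\max\{\log x,0\}$. The notation $A\lesssim A'$ means $A\leq CA'$. The constant $C$ is absolute, except in Section \ref{secito}, where it may depend on $a$ and $b$.

\subsection{The hyperbolic metric}

The length element of $\rho_t$ is $|dz|/\Upsilon_t(z)$, where $\Upsilon_t=Y_t/|g_t'|$. By the Schwarz lemma and Koebe's theorem \cite[Corollary 1.4]{Pom92},
\begin{equation} \label{koebe}
\Upsilon_t(z)/2\leq\delta_t(z)\leq2\Upsilon_t(z).
\end{equation}
In particular,
\begin{equation} \label{close}
|z-z'|\leq\delta_t(z)/100 \quad\text{implies}\quad z'\in\Omega_t \text{ and } \rho_t(z,z')\leq1/10 .
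\end{equation}
The functions $\log Y_t$ and $\log|Z_t|$ are $1$-Lipschitz for $\rho_t$. By the distortion theorem, if $\rho_t(z,z')\lesssim1$, then $|z-z'|+\delta_t(z')\lesssim\delta_t(z)$.

We also need short cross-cuts through the axis. They come from a familiar modulus argument; compare \cite[Lemma 4.4]{Kin15}.

\begin{lemma} \label{cut}
For every $t$ and $y>0$ there is $r\in[y,2y]$ such that the cross-cut
$$\ell_t(y)=\{z\in\Omega_t : |Z_t(z)|=r\}$$
lies in $B(\Gamma_t(y),C\delta_t(\Gamma_t(y)))$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Let $z_0=\Gamma_t(y)$ and $d=\delta_t(z_0)$. The arc $\Gamma_t[y,2y]$ lies in $B(z_0,C_1d)$ with $C_1$ absolute, and it meets the cross-cut $\{|Z_t|=r\}$ for every $r\in[y,2y]$. These cross-cuts are conformal images of concentric semicircles, so they form a family of modulus $(\log2)/\pi$. If all of them leave $B(z_0,\Lambda C_1d)$, where $\Lambda>1$, then this modulus is at most $2\pi/\log\Lambda$. That is impossible for large $\Lambda$.
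\end{proof}

\subsection{Transition hulls}

For $s\leq t$, let $K_{s,t}=g_s(K_t\setminus K_s)$. By \cite[Lemma 4.13]{Law05},
\begin{equation} \label{size}
K_{s,t}\subset\cl B\Big(\lambda_s,\ 4\max\big\{\sqrt{t-s},\ \max_{s\leq u\leq t}|\lambda_u-\lambda_s|\big\}\Big).
\end{equation}
If $K_{s,t}\subset\cl B(\lambda_s,r)$, then $|g_t-g_s|\leq3r$ on $\Omega_t$ \cite[Corollary 3.44]{Law05}, and $|\lambda_t-\lambda_s|\leq4\diam K_{s,t}\leq 8r$ \cite[Lemma 4.1]{LR12}. Hence
\begin{equation} \label{move}
K_{s,t}\subset\cl B(\lambda_s,r) \quad\text{implies}\quad |Z_t-Z_s|\leq11r \text{ on } \Omega_t .
\end{equation}
Taking $s=0$, we see that every $z$ with $|Z_t(z)|\leq2$ for some $t\leq1$ satisfies
\begin{equation} \label{R}
|z|<R:=50\max\Big\{1,\ \max_{t\leq1}|\lambda_t|\Big\}.
\end{equation}

\subsection{The flow of a point}

Fix $z\in\Hy$ and drop it from the notation. For $t<T_z$ define
$$\theta=\arg Z\in(0,\pi), \qquad p=\frac{X}{|Z|^2}=\frac{\cos\theta}{|Z|}, \qquad q=\frac{Y}{|Z|^2}=\frac{\sin\theta}{|Z|},$$
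so that $1/Z=p-iq$. From \eqref{LE} and $\partial_t\log g_t'=-2/Z^2$ we get
\begin{equation} \label{ode}
\partial_t\log Y=-2(p^2+q^2), \qquad \partial_t\log\Upsilon=-4q^2, \qquad \partial_t\arg g_t'=4pq .
\end{equation}
If $T_z<\infty$, then $Y_t\downarrow0$ as $t\uparrow T_z$. When $\lambda$ has the form \eqref{Ito}, It\^o's formula gives $d\log Z=(2-\kappa/2)Z^{-2}dt-Z^{-1}d\lambda$. Its real and imaginary parts are
\begin{align}
d\log|Z|&=(2-\kappa/2)(p^2-q^2)\,dt-p\,d\lambda, \label{dmod}\\
d\theta&=(\kappa-4)pq\,dt+q\,d\lambda. \label{dtheta}
\end{align}
We record two consequences. With $h=\log(|Z|/Y)=-\log\sin\theta\geq0$,
\begin{align}
dh&=\big((4-\kappa/2)p^2+(\kappa/2)q^2\big)\,dt-p\,d\lambda, \label{dh}\\
d\log\tan(\theta/2)&=(\kappa/2-4)\frac{\cos\theta}{|Z|^2}\,dt+\frac{d\lambda}{|Z|}. \label{dtan}
\end{align}

\section{H\"older branches and the existence of a curve} \label{secdet}

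This section is deterministic, and all times lie in $[0,1]$. The proof of Theorem \ref{det} follows a low point $w$ of the axis backward in time. It has three steps.
\begin{enumerate}
\item[(i)] By (R), the branch of $w$ is thin whenever $|Z_s(w)|$ is small.
\item[(ii)] By (H), a thin branch is short.
\item[(iii)] As long as the branch of $w$ is short, the hull grows only behind a small cross-cut near $w$. This confines the transition hull, so no distant point can descend to a low point of the axis.
\end{enumerate}
The following definition describes the outcome of the first step.

\begin{definition}
Let $0<\e<1/4$. A number $y_0\in(0,\e]$ is an \emph{$\e$-threshold} if $\delta_s<\e$ on $\beta_s(w)$ whenever $s\leq t$, $w$ lies on the axis $\Gamma_t$, and $|Z_s(w)|\leq y_0$.
\end{definition}

\begin{lemma} \label{thin}
If \textup{(R)} holds, then there is an $\e$-threshold for every $0<\e<1/4$.
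\end{lemma}

\begin{proof}
Take a finite subset $F$ of the dense set in (R) that comes within $\e/100$ of every point of $\Hy\cap B(0,R)$. For each $z\in F$ we choose $y(z)>0$ with the following property: if $z\in\Omega_s$ and
\begin{equation} \label{fatlow}
\delta_s(z)\geq\e/2, \qquad Y_s(z)\leq y(z),
\end{equation}
then $T_z\leq1$ and
\begin{equation} \label{frozen}
\sup_{s\leq u<T_z}\frac{Y_u(z)}{|Z_u(z)|}\leq\frac1{10}, \qquad \int_s^{T_z}\frac{Y_u(z)}{|Z_u(z)|^3}\,du\leq\frac1{100}.
\end{equation}
In the first two cases of (R), $Y_s(z)$ is bounded below as long as $\delta_s(z)\geq\e/2$, so we can arrange that \eqref{fatlow} never occurs. In the third case, a small value of $y(z)$ forces $s$ to be close to $T_z$, and \eqref{frozen} follows from \eqref{rot}. Let $y_0=\min\{\e,\min_{z\in F}y(z)/2\}$.

Suppose that $|Z_s(w)|\leq y_0$ and that some $z_1\in\beta_s(w)$ has $\delta_s(z_1)\geq\e$. We must show that $w$ does not lie on $\Gamma_t$ for any $t\geq s$. By \eqref{R} there is $z\in F$ with $|z-z_1|\leq\e/100$. Then $\rho_s(z,z_1)\leq1/10$, and since $Y_s(z_1)\leq y_0$, the point $z$ satisfies \eqref{fatlow}.

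Let $X,Y,Z$ refer to $z$, and define $\zeta_u\in\Hy$, for $s\leq u<T_z\wedge T_w$, by
$$Z_u(w)=X_u+Y_u\zeta_u .$$
Since $g_s(w)$ lies directly below $g_s(z_1)$, we have $|\zeta_s|\leq2$. The Loewner equation gives
$$\partial_u\zeta=\frac2Y\left(\frac1{X+Y\zeta}-\frac{X-Y\zeta}{|Z|^2}\right)=\frac{2Y(1+\zeta^2)}{|Z|^2(X+Y\zeta)}.$$
As long as $|\zeta|\leq3$, the first bound in \eqref{frozen} shows that $|\Re(X+Y\zeta)|\geq|Z|/2$, and so $|\partial_u\zeta|\leq40Y/|Z|^3$. By the second bound, $|\zeta|$ never reaches $3$.

Therefore $X_u(w)\neq0$ and $Y_u(w)\leq3Y_u(z)$ for $s\leq u<T_z\wedge T_w$. The latter inequality gives $T_w\leq T_z$. The former then says that $w$ stays off the axis for the rest of its lifetime.
\end{proof}

The second step counts the Whitney squares of each size along a branch, with hyperbolic length serving as the count.

\begin{lemma} \label{short}
Assume \textup{(H)} and let $0<\e<1/4$. Suppose that $m=|Z_s(w)|\leq1$ and that $\delta_s<\e$ on $\beta_s(w)$. Then there is a connected set $E_s(w)\subset\Omega_s$ that contains $w$, the arc $\Gamma_s[m/100,2m]$, and the cross-cuts $\ell_s(m)$ and $\ell_s(m/100)$, and that satisfies
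$$E_s(w)\subset B(w,\eta), \qquad \eta:=C_2C_0\,\e\log(1/\e).$$
Here $C_2\geq1$ is absolute.
\end{lemma}

\begin{proof}
Let $n\geq1$. By (H), the points of $\beta_s(w)$ with $2^{-n-1}<\delta_s\leq2^{-n}$ are at mutual hyperbolic distance $\lesssim C_0n$. The branch is a geodesic, so these points occupy hyperbolic length $\lesssim C_0n$. By \eqref{koebe}, they occupy Euclidean length $\lesssim C_0n2^{-n}$. Summing over those $n$ with $2^{-n-1}<\e$, we find that $\beta_s(w)$ has length $\lesssim C_0\e\log(1/\e)$.

The upper end of the branch is within hyperbolic distance $1$ of $\Gamma_s(m)$. Let $E_s(w)$ be the union of the branch, the geodesic joining these two points, the arc $\Gamma_s[m/100,2m]$, and the two cross-cuts. Both cross-cuts meet the arc, so this set is connected. The joining geodesic and the arc are at bounded hyperbolic distance from a point where $\delta_s<\e$. Hence they have diameter $\lesssim\e$, and $\delta_s\lesssim\e$ on them. By Lemma \ref{cut}, the cross-cuts also have diameter $\lesssim\e$.
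\end{proof}

\begin{lemma} \label{tail}
Assume \textup{(H)}, and let $y_0$ be an $\e$-threshold. Then for every $t\leq1$,
$$\diam\Gamma_t(0,y_0/2]\leq2\eta,$$
where $\eta$ is as in Lemma \ref{short}.
\end{lemma}

\begin{proof}
Suppose that $w,w'\in\Gamma_t(0,y_0/2]$ and $|w-w'|>2\eta$. For $s\leq t$ put $m_s=|Z_s(w)|$ and $m_s'=|Z_s(w')|$, and label the points so that $m_t<m_t'$. Let $[s_0,t]$ be the longest interval ending at $t$ on which $\max\{m_s,m_s'\}\leq y_0$. Since $Z_0$ is the identity and $|w-w'|>2y_0$, we have $s_0>0$. So the maximum equals $y_0$ at time $s_0$.

For $s\in[s_0,t]$, Lemma \ref{short} applies to both points. The disks $B(w,\eta)$ and $B(w',\eta)$ are disjoint, so $m_s\notin[m_s'/100,2m_s']$. By continuity, $m_s<m_s'/100$ on all of $[s_0,t]$. In particular,
$$m_{s_0}'=y_0, \qquad m_{s_0}<y_0/100 .$$

The cross-cut $\ell=\ell_{s_0}(y_0/100)$ lies in $B(w',\eta)$. It has the form $\{|Z_{s_0}|=r\}$ with $y_0/100\leq r\leq y_0/50$, and so it separates $w$, in $\Omega_{s_0}$, from the unbounded domain
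$$D=\{z\in\Omega_{s_0} : |Z_{s_0}(z)|>r\}.$$
For each $s\in[s_0,t]$, the connected set $E_s(w)\subset\Omega_{s_0}$ contains $w$ and misses $\ell$. It therefore misses $D$. In particular, $\ell_s(m_s)\cap D=\emptyset$.

We claim that $D\subset\Omega_t$. Suppose that $D\subset\Omega_s$ for some $s\in[s_0,t]$. Then $Z_s(D)$ is an unbounded connected subset of $\Hy$ that misses a semicircle about $0$ of radius at least $m_s$. Hence
$$|Z_s|>m_s\geq Y_s(w)\geq Y_t(w)>0 \quad\text{on } D.$$
By \eqref{size} and the uniform continuity of $\lambda$, there is $\tau>0$, independent of $s$, such that $D\subset\Omega_{\min\{s+\tau,t\}}$. Starting at $s_0$, we reach $t$ in finitely many steps, and the claim follows.

The claim says that $K_{s_0,t}\subset\cl B(\lambda_{s_0},y_0/50)$. Now \eqref{move} gives
$$m_t'\geq m_{s_0}'-11y_0/50>y_0/2,$$
which contradicts the choice of $w'$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{det}}]
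Lemma \ref{thin} provides a threshold for every $\e$, and $\eta\to0$ as $\e\to0$. By Lemma \ref{tail}, the functions $t\mapsto\Gamma_t(y)$ are uniformly Cauchy as $y\downarrow0$.
\end{proof}

\section{It\^o driving terms} \label{secito}

We now prove Theorem \ref{main}(i). Let $\lambda$ be as in \eqref{Ito}, with $a\leq\kappa_t\leq b$ and, without loss of generality, $b>0$. Brownian scaling preserves these assumptions, so it is enough to work on the time interval $[0,1]$. Put $\En=\int_0^1v_s^2\,ds$. Stochastic integrals will be controlled by the following form of the exponential martingale inequality.

\begin{lemma} \label{exp}
Let $\phi$ be a continuous adapted process, defined up to a predictable time $\tau$, and let $c,k>0$. With probability at least $1-e^{-ck/b}$,
$$\int_0^t\phi\,d\lambda\leq\frac{3c}4\int_0^t\phi^2\,ds+k+\frac{\En}c \quad\text{for all } t\leq1 \text{ with } t<\tau.$$
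\end{lemma}

\begin{proof}
Let $N_t=\int_0^t\phi\sqrt\kappa\,dB$. Since $\kappa\leq b$, the process
$$\exp\Big(\frac cb\Big(N_t-\frac c2\int_0^t\phi^2\,ds\Big)\Big)$$
is a positive local supermartingale started at $1$. It reaches $e^{ck/b}$ with probability at most $e^{-ck/b}$. For the drift, use $\phi v\leq c\phi^2/4+v^2/c$.
\end{proof}

The next lemma is the central estimate. When $a>4$, the flow cannot make two points hyperbolically distant unless it brings one of them close to the boundary or makes their distances to $\lambda_t$ very different. For two points on one branch, the second possibility is excluded.

\begin{lemma} \label{two}
Suppose that $a>4$, and let $c=(a-4)/4$. Fix $z,z'\in\Hy$ and $k\geq1$. With probability at least $1-e^{-ck/b}$,
$$\rho_t(z,z')\lesssim\rho_0(z,z')+\left|\log\frac{|Z_t(z)|}{|Z_t(z')|}\right|+\log\frac{\Upsilon_0(z)\Upsilon_0(z')}{\Upsilon_t(z)\Upsilon_t(z')}+k+\En$$
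for all $t\leq1$ such that $z,z'\in\Omega_t$.
\end{lemma}

\begin{proof}
Primed quantities refer to $z'$. Set
$$A_t=\int_0^t(p-p')^2\,ds, \qquad Q_t=\int_0^t(q^2+q'^2)\,ds=\frac14\log\frac{\Upsilon_0\Upsilon_0'}{\Upsilon_t\Upsilon_t'} .$$
The formula for hyperbolic distance in $\Hy$ reads
$$L_t:=2\log\cosh\frac{\rho_t(z,z')}2=\log\frac{|Z_t-\cl{Z_t'}|^2}{4Y_tY_t'} .$$
By \eqref{LE} and \eqref{ode},
$$\partial_tL=-\Re\frac4{Z\cl{Z'}}+\frac2{|Z|^2}+\frac2{|Z'|^2}=2(p-p')^2+2(q-q')^2 .$$
As $\rho_t-2\log2\leq L_t\leq\rho_t$ and $q,q'>0$, we obtain
\begin{equation} \label{rhoA}
\rho_t(z,z')\leq\rho_0(z,z')+2+2A_t+2Q_t .
\end{equation}

It remains to bound $A_t$. Let $S=\log|Z|-\log|Z'|$ and $P=|Z|^{-2}+|Z'|^{-2}$. Then $|Z|^{-2}-|Z'|^{-2}=-P\tanh S$ and $p^2-q^2=|Z|^{-2}-2q^2$, so \eqref{dmod} gives
$$dS=(\kappa/2-2)\big(P\tanh S+2(q^2-q'^2)\big)\,dt-(p-p')\,d\lambda .$$
By It\^o's formula, $G=\log\cosh S$ satisfies $dG=\mu\,dt-(p-p')\tanh S\,d\lambda$, where
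$$\mu=\Big(\frac\kappa2-2\Big)P\tanh^2S+\frac\kappa2\,\frac{(p-p')^2}{\cosh^2S}+(\kappa-4)(q^2-q'^2)\tanh S .$$
Now $P\geq(p-p')^2/2$ and $\tanh^2S+\cosh^{-2}S=1$. Since $\kappa/2-2\geq2c$, it follows that
$$\mu\geq c(p-p')^2-b(q^2+q'^2).$$
Apply Lemma \ref{exp} with $\phi=(p-p')\tanh S$. On the event given there,
$$|S_t|\geq G_t-G_0\geq\frac c4A_t-bQ_t-k-\frac{\En}c .$$
Together with \eqref{rhoA}, this proves the lemma.
\end{proof}

To pass from two fixed points to all points, we use the grids
$$F_n=\{z\in\Hy\cap2^{-n}(\Z+i\Z) : |z|\leq2^n\}, \qquad n\geq1 .$$
Note that $\#F_n\lesssim16^n$. For $z,z'\in F_n$ we have $2^{-n}\leq\Upsilon_0(z)=\Im z\leq2^n$ and $\rho_0(z,z')\lesssim n$.

\begin{lemma} \label{Hholds}
If $a>4$, then \textup{(H)} holds almost surely. One can take $C_0\lesssim n_0+\log R+\En$, where $n_0\geq1$ is a random integer with $\mathbb P(n_0>n)\lesssim e^{-n}$.
\end{lemma}

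\begin{proof}
Apply Lemma \ref{two} to all pairs in $F_n$, with $k=7bn/c$. The probability that it fails for some pair is $\lesssim256^ne^{-7n}\leq e^{-n}$. Let $n_0$ be the least positive integer such that there is no failure for any $n\geq n_0$.

Let $z,z'$ be as in (H), and put $d=\min\{\delta_t(z),\delta_t(z')\}$. Both $|Z_t(z)|$ and $|Z_t(z')|$ lie between $|Z_t(w)|$ and $\sqrt2|Z_t(w)|$, so $|z|,|z'|<R$. Let $n$ be the least integer with
\begin{equation} \label{choosen}
n\geq n_0, \qquad 2^n\geq R+1, \qquad 2^{-n}\leq d/100 .
\end{equation}
Choose $z_*,z_*'\in F_n$ within distance $2^{-n}$ of $z,z'$, respectively. By \eqref{close}, the corresponding hyperbolic distances are at most $1/10$. Hence $\big|\log|Z_t(z_*)/Z_t(z_*')|\big|\leq1$. By \eqref{koebe}, $\Upsilon_t\geq2^{-n}$ at both grid points. Lemma \ref{two} now gives
$$\rho_t(z,z')\lesssim n+\En\lesssim n_0+\log R+\En+\log^+(1/d),$$
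as required.
\end{proof}

\begin{lemma} \label{Rholds}
If $a>4$, then \textup{(R)} holds almost surely.
\end{lemma}

\begin{proof}
A countable dense set suffices, so fix $z\in\Hy$. We work on the event that $T_z\leq1$ and $\delta_t(z)$ does not tend to $0$. By \eqref{koebe} and \eqref{ode}, $\int_0^{T_z}q^2\,dt<\infty$ there. Consequently, $\int_0^tq\,d\lambda$ and $\int_0^tq\cos\theta\,d\lambda$ almost surely converge as $t\uparrow T_z$. Indeed, their martingale parts have finite quadratic variation, and their drifts converge by the Cauchy--Schwarz inequality.

Since $pq\cos\theta=q/|Z|-q^2\sin\theta$, equation \eqref{dtheta} gives
$$d\sin\theta=(\kappa-4)\frac q{|Z|}\,dt-\Big(\frac{3\kappa}2-4\Big)q^2\sin\theta\,dt+q\cos\theta\,d\lambda .$$
The integrals of the last two terms remain bounded, and so does $\sin\theta$. As $\kappa-4\geq a-4>0$, the function $q/|Z|=Y/|Z|^3$ is integrable on $[0,T_z)$.

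Because $|pq|\leq q/|Z|$, it follows from \eqref{dtheta} that $\theta_t$ converges as $t\uparrow T_z$. Finally, $\int_0^{T_z}|Z|^{-2}dt=\infty$ because $Y_t\to0$, whereas $|Z|^{-2}\sin^2\theta=q^2$ is integrable. So the limit of $\sin\theta=Y/|Z|$ is $0$. This is \eqref{rot}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}(i)}]
If $a>4$, combine Lemmas \ref{Hholds} and \ref{Rholds} with Theorems \ref{det} and \ref{RS}.

The case $b<8$ is known (Theorem \ref{known}). For completeness we include a short proof in the manner of \cite{Yua21}. Put $c=4-b/2>0$. By \eqref{dh} and Lemma \ref{exp} with $\phi=p$, a fixed point $z$ satisfies
$$\frac c4\int_0^tp^2\,ds\leq h_t+k+\frac{\En}c \quad\text{for all } t\leq1 \text{ with } t<T_z,$$
except with probability $e^{-ck/b}$. Take $k=4bn/c$. By \eqref{ode} and the Borel--Cantelli lemma, there is almost surely an $n_0$ such that
$$\log\frac{Y_0}{Y_t}\lesssim h_t+\log\frac{\Upsilon_0}{\Upsilon_t}+n+\En$$
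for all $n\geq n_0$, all $t\leq1$, and all points of $F_n\cap\Omega_t$.

Let $y\leq1$ and $d=\delta_t(\Gamma_t(y))$, and take the least $n$ satisfying \eqref{choosen}. A point of $F_n$ within $2^{-n}$ of $\Gamma_t(y)$ has $h_t\leq1$, $Y_t\leq2y$, and $\Upsilon_t\geq2^{-n}$. Thus
$$\log(1/y)\lesssim n_0+\log R+\En+\log^+(1/d).$$
As $d\leq R$, this means that $d\leq Cy^\alpha$, where $\alpha>0$ and the random constant $C$ do not depend on $t$ or $y$. By \eqref{koebe}, $|\Gamma_t'(y)|\leq2d/y\leq2Cy^{\alpha-1}$, which gives uniform convergence.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cadlag}}]
Define stopping times by $\tau_0=0$ and
$$\tau_{j+1}=(\tau_j+1)\wedge\inf\{t>\tau_j : |\kappa_t-\kappa_{\tau_j}|\geq1\}.$$
Since $\kappa$ is right-continuous with left limits, $\tau_j\to\infty$. On $[\tau_j,\tau_{j+1})$ the diffusivity stays in one of the countably many intervals $[0,7]$ and $[5,N]$, $N=8,9,\dots$. For each such interval, truncate $\kappa_{\tau_j+t}$ to it and apply Theorem \ref{main}(i) in the filtration shifted by $\tau_j$. It follows that, almost surely, the axes $\tilde\Gamma_t$ of the driving term $\lambda_{\tau_j+t}-\lambda_{\tau_j}$ converge uniformly for $0\leq t\leq\tau_{j+1}-\tau_j$.

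Suppose inductively that $\Gamma_t(y)$ converges uniformly on $[0,\tau_j]$. Then $f_{\tau_j}$ is continuous on $\cl\Hy$ by Theorem \ref{RS}. The identity
$$\Gamma_{\tau_j+t}(y)=f_{\tau_j}\big(\lambda_{\tau_j}+\tilde\Gamma_t(y)\big)$$
extends the uniform convergence to $[0,\tau_{j+1}]$. Theorem \ref{RS} completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{stable}}]
We may assume that $7\leq\kappa_n\leq9$. A superscript $n$ refers to the driving term $\sqrt{\kappa_n}B$, and quantities without one refer to $\sqrt8B$. By Lemma \ref{Hholds}, the constants $C_0^n$ form a tight sequence.

Fix $0<\e<1/4$. Take $R$ large enough for all of these chains, and choose the finite set $F$ in the proof of Lemma \ref{thin} among the points with rational coordinates. For $\kappa=8$, equation \eqref{dtan} shows that $\log\tan(\theta/2)$ is a continuous local martingale, which cannot tend to $+\infty$ or to $-\infty$. So the third case of (R) almost surely occurs for no rational point. Each $z\in F$ therefore has a time $\tau_z<T_z$, $\tau_z\leq1$, with $\tau_z=1$ or $\Upsilon_{\tau_z}(z)<\e/4$.

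By continuous dependence in \eqref{LE}, the same is true of the $n$th chain for all large $n$, and $Y^n_s(z)\geq Y_{\tau_z}(z)/2$ for $s\leq\tau_z$. With $y(z)=Y_{\tau_z}(z)/3$, condition \eqref{fatlow} then never occurs, in these chains or in the limiting one. Thus a single $y_0$ is an $\e$-threshold for all of them. For large $n$, Lemma \ref{tail} gives
$$\sup_{t\leq1}|\gamma^{\kappa_n}(t)-\gamma^8(t)|\leq2C_2(C_0^n+C_0)\,\e\log\frac1\e+\sup_{t\leq1}|\Gamma^n_t(y_0/2)-\Gamma_t(y_0/2)|.$$
The last term tends to $0$ almost surely, since the driving terms converge uniformly. As $\e$ was arbitrary, the result follows from tightness.
\end{proof}

\section{A martingale that generates a spiral} \label{secspiral}

It remains to prove Theorem \ref{main}(ii). The proof of Lemma \ref{Rholds} suggests how to proceed. When $\kappa=4$, the angle $\theta$ has no drift, so the chain can turn around $z$ while $\theta$ stays small. When $\kappa=8$, the angle cannot tend to $0$, so we can raise it again and repeat. We first check that a curve cannot turn forever in this way.

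\begin{lemma} \label{wind}
Suppose that a chain is generated by a curve $\gamma$ on $[0,T]$, with $T<\infty$. If $z\in\Omega_t$ for all $t<T$ and $\inf_{t<T}\delta_t(z)>0$, then $\arg g_t'(z)$, chosen continuously in $t$, is bounded on $[0,T)$.
\end{lemma}

\begin{proof}
The point $z$ is not on $\gamma[0,T]$. Choose a closed segment from $z$ to $\R$ that misses $\gamma(T)$, and then $s<T$ such that it misses $\gamma[s,T]$. By Carath\'eodory's theorem, $f_s$ is continuous on $\cl\Hy$. Let $V$ be the component containing $g_s(z)$ of the relatively open set $\{\zeta\in\cl\Hy : f_s(\zeta)\notin\gamma[s,T]\}$. Following the segment until it first meets $\partial\Omega_s$, we see that $V$ contains a real point $x$.

The set $f_s(V\cap\Hy)$ is connected, contains $z$, and misses $\gamma[0,T]$. It therefore lies in $\Omega_t$ for all $t\in[s,T)$. By reflection, the maps $\varphi_t=g_t\circ f_s$ extend univalently to one fixed domain, the union of $V$ and its mirror image, and $\varphi_t'(x)>0$. The distortion theorem bounds $\varphi_t''/\varphi_t'$ on compact subsets of this domain, uniformly in $t$. So the change in $\arg\varphi_t'$ along a fixed rectifiable path from $x$ to $g_s(z)$ is bounded. This change is continuous in $t$ and vanishes at $t=s$. Hence it equals $\arg g_t'(z)-\arg g_s'(z)$.
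\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}(ii)}]
Let $\alpha_j=1/(j\log^2j)$ for $j\geq j_0$. We take $j_0$ so large that
$$\sum_{j\geq j_0}\alpha_j\leq\frac15 \qquad\text{and}\qquad \log\frac{\sin\alpha_{j+1}}{\sin(\alpha_j/2)}\geq\frac12 \quad\text{for } j\geq j_0 .$$
Note that $\sum_j\alpha_j\log(1/\alpha_j)=\infty$. We follow the point $z=e^{i\alpha_{j_0}}$ and define $\kappa_t$ in cycles $j=j_0,j_0+1,\dots$. Cycle $j$ begins with $\theta=\alpha_j$ and has two phases.
\begin{enumerate}
\item[(1)] Set $\kappa_t=4$ until $\theta$ reaches $\alpha_j/2$ or $\pi/4$. In the latter case, abandon the construction and keep $\kappa_t=4$ forever.
\item[(2)] Set $\kappa_t=8$ until $\theta$ reaches $\alpha_{j+1}$.
\end{enumerate}
Let $\mathcal G$ be the event that the construction is never abandoned. On $\mathcal G$, let $T$ be the limit of the starting times of the cycles, and put $\kappa_t=4$ for $t\geq T$. We will use the two clocks
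$$u_t=\int_0^t\frac{ds}{|Z|^2}=\frac12\log\frac{Y_0}{Y_t}, \qquad \sigma_t=4\int_0^tq^2\,ds=\log\frac{\Upsilon_0}{\Upsilon_t}.$$

First, every phase ends before $T_z$. To see this, note that $u_t\to\infty$ as $t\uparrow T_z$. This is clear if $T_z<\infty$. If $T_z=\infty$ and $u$ were bounded, then $\log|Z|$ would converge by \eqref{dmod}, and $u$ would be unbounded after all. In an unending first phase, $\theta$ would thus be a bounded martingale of infinite quadratic variation. In an unending second phase, $\log\tan(\theta/2)$ would be a local martingale of infinite quadratic variation that is bounded above. Both are impossible.

In the clock $\sigma$, equation \eqref{dtheta} says that $\theta$ is a standard Brownian motion during first phases. During second phases, $d\theta=\cot\theta\,d\sigma+\sqrt2\,d\tilde B$ for a Brownian motion $\tilde B$. So cycle $j$ is abandoned with probability at most $\alpha_j$, and $\mathbb P(\mathcal G)\geq1/2$. We claim that, almost surely on $\mathcal G$,
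\begin{equation} \label{three}
\inf_{t<T}\delta_t(z)>0, \qquad \lim_{t\uparrow T}\arg g_t'(z)=\infty, \qquad T<\infty .
\end{equation}
By Lemma \ref{wind}, this will finish the proof.

The first phase of cycle $j$ has expected $\sigma$-duration at most $(\alpha_j/2)(\pi/4-\alpha_j)\leq\alpha_j$. In the second phase, $\theta^2-2\sigma$ is a local submartingale and $\theta\leq\alpha_{j+1}$, so the expected $\sigma$-duration is at most $\alpha_{j+1}^2/2$. These bounds are summable. Hence $\sigma$ is bounded on $[0,T)$, which is the first statement in \eqref{three}.

By \eqref{ode}, $d\arg g_t'(z)=\cot\theta\,d\sigma$, and this is non-negative in all phases. Let $\xi_j$ be the increase of $\arg g_t'(z)$ in the first phase of cycle $j$, with $\xi_j=0$ if that cycle never begins. Condition on the past at the start of the cycle, and let $\alpha_j\leq x\leq1/4$. With probability at least $\alpha_j/(4x)$, the angle reaches $2x$ before $\alpha_j/2$. By scaling, it then remains in $(x,3x)$ for $\sigma$-time $x^2$ with a fixed positive probability. As $\cot\theta\geq1/(2\theta)$ on $(0,\pi/4]$, this makes $\xi_j\geq x/6$. Therefore
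$$\mathbb E\big[\min\{\xi_j,1\}\mid\text{past}\big]\gtrsim\int_{\alpha_j}^{1/4}\frac{\alpha_j}x\,dx=\alpha_j\log\frac1{4\alpha_j}.$$
On $\mathcal G$ these conditional expectations have infinite sum. L\'evy's conditional Borel--Cantelli lemma, for bounded non-negative variables, gives $\sum_j\xi_j=\infty$. This is the second statement. Since $4pq\leq2/|Z|^2$, it also shows that $u_t\to\infty$ as $t\uparrow T$.

For the third statement, let $M_t=-\int_0^tp\,d\lambda$. This is a time-changed Brownian motion with $\langle M\rangle_t\leq8u_t$, so $\sup_{s\leq t}|M_s|=o(u_t)$ as $t\uparrow T$. Let $u_t^{(1)}$ be the part of $u_t$ accumulated in first phases. By \eqref{dh}, the process $h-M-2u^{(1)}$ is non-decreasing.

Each second phase lowers $h$ by at least $1/2$, and so it lowers $M$ by at least $1/2$. By the law of large numbers, a Brownian motion makes only $O(U)$ such descents on disjoint subintervals of $[0,U]$. Thus the index $j$ of the cycle in progress at time $t$ is $O(u_t)$. During the first phase of cycle $j$ we have $h\leq-\log\sin(\alpha_j/2)\lesssim\log j$, and $u^{(1)}$ is constant during second phases. It follows that
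$$2u_t^{(1)}\leq O(\log u_t)+\sup_{s\leq t}|M_s|=o(u_t).$$

By \eqref{dmod}, $\log|Z|$ has no drift in first phases, and it has drift $-2\cos(2\theta)\,du\leq-du$ in second phases. Hence
$$\log|Z_t|\leq-\big(u_t-u_t^{(1)}\big)+M_t\leq-u_t/2$$
once $u_t$ is large. We conclude that $T=\int|Z|^2\,du<\infty$, and \eqref{three} is proved.
\end{proof}

We close with two questions. First, the $\e$-thresholds in Lemma \ref{thin} are obtained qualitatively, so Theorem \ref{main} gives no modulus of continuity in capacity time when $8\in[a,b]$. Is the logarithmic modulus of $\SLE_8$, found in \cite{KMS21}, the worst possible among deterministic diffusivities with values in a compact subset of $(4,\infty)$? Second, the construction above switches between $4$ and $8$ in response to the chain. Does every bounded, measurable, deterministic diffusivity generate a curve?

\end{document}
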